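# Algebraic relations between the periods of Lubin–Tate groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the algebraic relations between the values of the Gross–Hopkins period matrix at points of Lubin–Tate space with algebraic coordinates. The Zariski closure over $\overline{\mathbb Q}$ of any finite family of such values is a torsor under a connected group defined by tensors. At a point whose first coordinate is non-zero, the only relation is that the determinant equals $1$. The origin is the only algebraic point with algebraic image under the period map. At points with multiplicatively independent coordinates, all the Taylor coefficients of the period map are algebraically independent.

## Introduction

Let $F|\mathbb Q_p$ be a finite extension, with a uniformizer $\pi$ which is algebraic over $\mathbb Q$. The coordinates of Gross and Hopkins [GH] identify the Lubin–Tate space of height $n\geq 2$ with the open unit polydisc of dimension $n-1$. The period map $\breve\pi=[f_0:\dots:f_{n-1}]$ from this polydisc to $\mathbb P^{n-1}$ is étale and surjective, and its fibres are Hecke orbits. In his cellular decomposition of the Lubin–Tate tower, Fargues [Fa, §2.4] uses displays to write $(f_0,\dots,f_{n-1})$ as the first row of an infinite product $\Phi(x)$ with values in $\mathrm{SL}_n$. The matrix $\Phi(x)$ compares the Dieudonné module of the special fibre with the de Rham realization of the deformation $x$.

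The purpose of this article is to prove the analogue of Grothendieck's period conjecture for $\Phi$. A point of the polydisc is called *algebraic* if its coordinates lie in $\overline{\mathbb Q}\subset\mathbb C_p$.

**Theorem A.** *Let $\alpha^{(1)},\dots,\alpha^{(s)}$ be algebraic points. The Zariski closure over $\overline{\mathbb Q}$ of $(\Phi(\alpha^{(1)}),\dots,\Phi(\alpha^{(s)}))$ in $\mathrm{SL}_n^s$ is a coset of a connected algebraic subgroup.*

This subgroup is the stabilizer of the tensors whose transform by $\Phi$ is a polynomial along a monomial family through the given points (Definition 3.1 and Section 5.1). Such tensors play the part of algebraic cycles.

**Theorem B.** *Let $\alpha\neq0$ be an algebraic point, and let $h$ be the smallest index with $\alpha_h\neq0$.*

1. *The point $\breve\pi(\alpha)$ does not belong to $\mathbb P^{n-1}(\overline{\mathbb Q})$.*
2. *If $h$ is prime to $n$, the entries of $\Phi(\alpha)$ generate a field of transcendence degree $n^2-1$. In particular, $f_0(\alpha)\neq 0$ and the $n-1$ numbers $f_i(\alpha)/f_0(\alpha)$ are algebraically independent.*

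The hypothesis of (2) holds whenever $\alpha_1\ne0$. When $n$ is prime it holds for every $\alpha\ne0$.

**Theorem C.** *Let $\alpha^{(1)},\dots,\alpha^{(s)}$ be algebraic points whose $s(n-1)$ coordinates are non-zero and multiplicatively independent. The numbers*
$$\partial^a(f_i/f_0)(\alpha^{(j)}),\qquad a\in\mathbb N^{n-1},\quad 1\le i\le n-1,\quad 1\le j\le s,$$
*are algebraically independent over $\overline{\mathbb Q}$. Moreover, the period map satisfies no non-trivial algebraic partial differential equation over $\mathbb C_p(x_1,\dots,x_{n-1})$.*

The starting point is that the product formula for $\Phi$ is a system of functional equations for $x\mapsto x^q$, of the kind introduced by Mahler [Ma]. Over $\mathbb C$, the equality between the transcendence degree of the solutions of such a system and that of their values is due to Nishioka [Ni] in one variable, and to Adamczewski and Faverjon [AF2] in several. Theorem 4.1 below is a $p$-adic counterpart of their results. As in [AF1], an auxiliary polynomial is evaluated at the partial products of the system. The construction of the group follows difference Galois theory [PS], and the passage from the group to differential independence follows the pattern of [DHR]. What is specific to Lubin–Tate space is the computation of the group. It comes from the jump of the Newton polygon between the supersingular point and the generic point of a monomial family. For period theorems in equal characteristic, see [Pa] and [CWY].

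The article is divided as follows.

- Sections 1 and 2 fix the notation and define a class of infinite products which contains $\Phi$ and its jets.
- Section 3 attaches an algebraic group to such a product.
- Section 4 proves that this group governs the relations between the values.
- Section 5 applies this to $\Phi$ and computes the group. It contains the proofs of Theorems A and B.
- Section 6 treats the derivatives and proves Theorem C.

*Prerequisites: we use the slope decomposition of isocrystals [Man], the elementary properties of heights, and a proposition of Serre recalled in Section 5.3. No result of transcendence theory is assumed.*

*Warning: the algebraic structure used here is the one given by the Gross–Hopkins coordinates. A Shimura variety gives Lubin–Tate space another one. The period conjecture for that structure is the conjecture on André's $p$-adic periods ([An], [AnF]), and we do not prove it. We also leave the group of Theorem A undetermined in the cases not covered by Theorems B and C. The results on complex periods announced in [OAI] are not used.*

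## The case of height two

Let $q$ be the cardinality of the residue field of $F$. For $n=2$ we have
$$\Phi(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\x^q/\pi&1\end{pmatrix}\begin{pmatrix}1&x^{q^2}\\0&1\end{pmatrix}\begin{pmatrix}1&0\\x^{q^3}/\pi&1\end{pmatrix}\cdots$$
Put $f=f_1/f_0$. Theorem C says that for every algebraic $\alpha$ with $0<|\alpha|<1$, the numbers $f(\alpha),f'(\alpha),f''(\alpha),\dots$ are algebraically independent.

For several points some hypothesis is needed. Let $\alpha$ be a root of the Eisenstein polynomial
$$x^{q^2+q}+\pi x^{q^2-1}+\pi .$$
The upper right entry of the product of the first four factors is $x+x^{q^2}(1+x^{q+1}/\pi)$, and it vanishes at $\alpha$. Hence $\breve\pi(\alpha)=\breve\pi(\alpha^{q^4})$. Theorem A accounts for this relation, since $\Phi(x)\Phi(x^{q^4})^{-1}$ is a polynomial.

## 1. Hypotheses and notation

We keep $F$, $\pi$, $q$ and $n$ as above. The valuation $v$ of $\mathbb C_p$ is normalized by $v(\pi)=1$. Algebraic groups and their representations are defined over $\overline{\mathbb Q}$, and representations are finite dimensional.

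### 1.1. The period matrix

Let $e_0,\dots,e_{n-1}$ be the standard basis and $E_{ij}$ the elementary matrices. Put $e_n=e_0$. Define $B$ by
$$Be_0=e_1,\qquad Be_j=\pi e_{j+1}\quad(1\le j\le n-1),$$
so that $B^n=\pi^{n-1}$. For $x=(x_1,\dots,x_{n-1})$ put
$$C(x)=1+\sum_{i=1}^{n-1}x_iE_{0i},\qquad A(x)=C(x)B .$$
Powers of $x$ are taken coordinatewise. The matrix $A$ is the Frobenius matrix of the universal display, and $B$ is that of the special fibre.

**Definition 1.1.** The period matrix is
$$\Phi(x)=\lim_{k\to\infty}A(x)A(x^q)\cdots A(x^{q^{k-1}})B^{-k}=\prod_{k\ge0}B^kC(x^{q^k})B^{-k},$$
where the factors are ordered from left to right.

The product converges $x$-adically and on the open unit polydisc, and $\det\Phi=1$. Its first row $(f_0,\dots,f_{n-1})$ defines $\breve\pi$; see [Fa, §2.4] and [Zi, Proposition 71].

### 1.2. The functional equation

We have
$$\Phi(x)=C(x)\,B\,\Phi(x^q)\,B^{-1}.\tag{1}$$
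If $Q=q^m$ with $n\mid m$, then
$$\Phi(x)=M_Q(x)\Phi(x^Q),\qquad M_Q(x)=\pi^{-m(n-1)/n}A(x)\cdots A(x^{q^{m-1}})\in \mathrm{SL}_n(\overline{\mathbb Q}[x]).\tag{2}$$

## 2. Frobenius products

### 2.1. Definition

Let $z=(z_1,\dots,z_r)$, with $r\geq1$, and $\lambda$ be variables. The variable $\lambda$ is only needed for derivatives. Put $S=\overline{\mathbb Q}[z,\lambda]$, and let $\mathcal K$ be its fraction field. Let $Q>1$ be a power of $p$, and let $\sigma$ be the substitution
$$(z,\lambda)\longmapsto(z^Q,Q\lambda).$$
Let $G$ be a closed subgroup of a special linear group.

**Definition 2.1.** A *Frobenius product* with values in $G$ is an element $\Psi\in G(\overline{\mathbb Q}[[z]][\lambda])$ such that $\Psi(0,\lambda)=1$ and such that $M=\Psi\,\sigma(\Psi)^{-1}$ belongs to $G(S)$.

One then has $M(0,\lambda)=1$ and
$$\Psi=M\,\sigma(M)\,\sigma^2(M)\cdots .$$
The definition still holds if $Q$ is replaced by one of its powers.

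Let $\mathcal A$ be the ring of polynomials in $\lambda$ whose coefficients are power series over $\mathbb C_p$ converging on the open unit polydisc. For every $\rho<1$, the matrices $\sigma^k(M)$ tend to $1$ uniformly on $\{|z_i|\le\rho,\ |\lambda|\le1\}$. Therefore $\Psi\in G(\mathcal A)$.

### 2.2. A non-vanishing lemma

Let $\beta=(\beta_1,\dots,\beta_r)$ be a tuple of multiplicatively independent non-zero algebraic numbers with $v(\beta_i)>0$. Put
$$b_k=(\beta^{Q^k},Q^k)\qquad(k\geq0).$$

For $f=\sum_ac_a(\lambda)z^a\in\mathcal A$, convergence at $\beta$ gives a constant $c_f$ such that
$$v\big(c_a(Q^k)\beta^{aQ^k}\big)\ \ge\ (Q^k-1)\,v(\beta^a)-c_f\qquad\text{for all }a,k.\tag{3}$$

The next lemma replaces Masser's vanishing theorem [Mas]. It is elementary because $Q^k$ tends to $0$ in $\mathbb C_p$.

**Lemma 2.2.** *If $f\in\mathcal A$ is non-zero, then $f(b_k)\neq0$ for all large $k$.*

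*Proof.* Let $w$ be the minimum of $v(\beta^a)$ over the $a$ with $c_a\ne0$. Let $I$ be the finite set of such $a$ at which it is attained, and fix $a_0\in I$. By (3) there is an $\eta>0$ such that the terms with $a\notin I$ contribute to $f(b_k)$ an element of valuation at least $(Q^k-1)(w+\eta)-c_f$.

For $a\in I$ the number $u_a=\beta^{a-a_0}$ is a unit. Let $\omega_a$ be its Teichmüller component, and put $\ell_a=\log u_a$. No ratio $u_a/u_{a'}$ with $a\neq a'$ is a root of unity, so the $\ell_a$ are distinct. For large $k$ the terms with $a\in I$ add up to
$$\beta^{a_0Q^k}g_k(Q^k),\qquad\text{where}\quad g_k(y)=\sum_{a\in I}\omega_a^{Q^k}c_a(y)\exp(\ell_ay).$$

The series $\exp(\ell_a y)$ are linearly independent over $\mathbb C_p[y]$. So $g_k$ is a non-zero power series, convergent near $0$. Only finitely many distinct series $g_k$ occur, and therefore $v(g_k(Q^k))=O(k)$. The contribution of $I$ thus has valuation $Q^kw+O(k)$, and it dominates the rest. ∎

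## 3. The group of a Frobenius product

Fix a Frobenius product $\Psi$ with values in $G$.

**Definition 3.1.** A vector $u$ of a representation $V$ of $G$ is *polynomial* if $\Psi u\in V\otimes S$. The *group of $\Psi$* is the subgroup $H\subset G$ which fixes all polynomial vectors of all representations.

By noetherianity, and by taking a direct sum, $H$ is the stabilizer of a single polynomial vector $u_0$. Put $w_0=\Psi u_0$. It satisfies $M\sigma(w_0)=w_0$.

**Lemma 3.2.** *A line of $V\otimes\mathcal K$ which is stable under $M\sigma$ is generated by $\Psi u$ for a polynomial vector $u\in V$.*

*Proof.* Choose a generator $w\in V\otimes S$ whose coordinates have no common factor. Since $\sigma$ is a finite map and $M$ is invertible over $S$, the coordinates of $M\sigma(w)$ have no common factor either. Hence $M\sigma(w)=cw$ with $c\in\overline{\mathbb Q}^\times$.

The series $y=\Psi^{-1}w$ then satisfies $\sigma(y)=cy$. Comparing terms of lowest positive degree in $z$ shows that $y$ does not depend on $z$. So $y=\lambda^ju$ with $u\in V$. Now $\lambda^j$ divides $w=\lambda^j\Psi u$, which forces $j=0$. ∎

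**Proposition 3.3.**

1. *The Zariski closure of $\Psi$ over $\mathcal K$ is $\mathcal T=\{g\in G_{\mathcal K}\mid gu_0=w_0\}$. In particular the entries of $\Psi$ have transcendence degree $\dim H$ over $\mathcal K$.*
2. *The group $H$ is connected.*
3. *In a representation of $G$, every line stable under $H$ is generated by a polynomial vector. Hence $H$ acts trivially on it.*

*Proof.* (1) Let $\mathcal L$ be the fraction field of $\overline{\mathbb Q}[[z]][\lambda]$. We have $\mathcal T_{\mathcal L}=\Psi H$. Let $I\subset\mathcal K[G]$ be the ideal of functions vanishing at $\Psi$. We must show that $I$ vanishes on $\Psi H$.

Let $G$ act on its coordinate ring by $(gR)(Y)=R(g^{-1}Y)$. Let $V\subset\overline{\mathbb Q}[G]$ be a finite dimensional subrepresentation, and put $I_V=I\cap(V\otimes\mathcal K)$. For $R\in I_V$,
$$(M\sigma R)(\Psi)=(\sigma R)(\sigma\Psi)=\sigma(R(\Psi))=0 .$$
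So the top exterior power of $I_V$ is a line stable under $M\sigma$. By Lemma 3.2 it is generated by $\Psi u$ with $u$ polynomial. Hence $\Psi H\Psi^{-1}$ stabilizes $I_V\otimes\mathcal L$. For $R\in I_V$ and $g\in H$ we get
$$R(\Psi g)=\big((\Psi g^{-1}\Psi^{-1})R\big)(\Psi)=0 .$$
Since $I$ is the union of the $I_V$, this proves (1).

(2) The morphism $w_0$ sends $\mathbb A^{r+1}$ into the closure of the orbit $Gu_0$. Let $\Sigma\subset\mathbb A^{r+1}$ be the closed set on which $w_0$ is not in the orbit itself. It does not meet $\{z=0\}$.

The equation $M\sigma(w_0)=w_0$ gives $\Sigma=\sigma^{-1}(\Sigma)$. So $\Sigma$ is stable under multiplication of the $z_i$ by all roots of unity of order a power of $Q$. By Zariski density it is stable under $\mathbb G_m^r$. A non-empty closed set with this property meets $\{z=0\}$, so $\Sigma$ is empty.

Thus $\mathcal T$ extends to an $H$-torsor over $\mathbb A^{r+1}$. The quotient of this torsor by the identity component $H^\circ$ is a finite étale covering of $\mathbb A^{r+1}_{\overline{\mathbb Q}}$, and is therefore trivial. By (1), $\mathcal T$ is irreducible. Hence $H=H^\circ$.

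(3) If a line $\ell$ is stable under $H$, the map $g\mapsto g\ell$ is constant on $\mathcal T$. So $\Psi\ell$ is defined over $\mathcal K$. It is stable under $M\sigma$, and Lemma 3.2 applies. ∎

**Remark 3.4.** It follows from (1) that for a homomorphism $\rho:G\to G'$, the group of $\rho(\Psi)$ is $\rho(H)$.

## 4. The period theorem

Let $\Psi$ be a Frobenius product with group $H$, and let $\beta$ be as in Section 2.2. Put $\theta=\Psi(\beta,1)\in G(\mathbb C_p)$.

**Theorem 4.1.** *The Zariski closure of $\theta$ over $\overline{\mathbb Q}$ is*
$$Z=\{g\in G\mid gu_0=w_0(\beta,1)\},$$
*and $Z_{\mathbb C_p}=\theta H$.*

*Proof.* The variety $Z$ is defined over $\overline{\mathbb Q}$ and contains $\theta$. So $Z_{\mathbb C_p}=\theta H$, and $Z$ is irreducible of dimension $d=\dim H$. Let $t$ be the transcendence degree of the entries of $\theta$. We assume $t<d$ and derive a contradiction.

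Fix a number field $K$ containing the $\beta_i$ and the coefficients of $M$, and hence those of $\Psi$. Below, $L$ is a large integer. The positive constants $c_1,c_2,\dots$ depend neither on $L$ nor on $k$.

*An analytic family with algebraic values.* Consider
$$\Xi=\theta\,\Psi^{-1}\in G(\mathcal A).$$
The functional equation gives
$$\Xi(b_k)=M(b_0)M(b_1)\cdots M(b_{k-1})\in G(K).\tag{4}$$

Write $\mathrm{ht}$ for the absolute logarithmic affine height of a tuple. We have $\mathrm{ht}(b_j)=O(Q^j)$, and so $\mathrm{ht}(M(b_j))=O(Q^j)$. The height of a product of two matrices is at most the sum of their heights plus a constant. Therefore
$$\mathrm{ht}(b_k,\Xi(b_k))\le c_1Q^k.\tag{5}$$

The entries of $\Xi$ and those of $\Psi$ generate the same field over $\mathbb C_p(z,\lambda)$. A relation between the entries of $\Psi$ with coefficients in $\mathbb C_p[z,\lambda]$ can be expanded along a basis of $\mathbb C_p$ over $\overline{\mathbb Q}$, which gives relations with coefficients in $S$. By Proposition 3.3, this field thus has transcendence degree $d$. Choose entries $\xi_1,\dots,\xi_d$ of $\Xi$ which are algebraically independent over $\mathbb C_p(z,\lambda)$.

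*The auxiliary function.* Consider the polynomials $R$ over $K$ in $r+1+d$ variables, of degree at most $L$ in each. They form a space of dimension $(L+1)^{r+1+d}$. Put
$$f=R(z,\lambda,\xi_1,\dots,\xi_d)\in\mathcal A .$$

The degree of $f$ in $\lambda$ is at most $c_2L$. Each coefficient of $f$ lies in the $K$-span of the monomials of degree at most $dL$ in the entries of $\theta$. By the Hilbert function of the algebra $K[\theta]$, this span has dimension at most $c_3L^t$.

Hence the vanishing of all terms of $f$ of total degree less than $T$ in $z$ amounts to at most $c_4T^rL^{1+t}$ linear conditions over $K$. As $d-t\geq1$, there is a non-zero solution $R$ with
$$T\ge c_5L^{1+1/r}.\tag{6}$$
By the choice of the $\xi_i$, the corresponding function $f$ is non-zero.

*Comparison of two estimates.* Fix $L$ and $R$, and let $k$ tend to infinity. By (4), $f(b_k)$ belongs to $K$. By Lemma 2.2 it is non-zero for large $k$. The product formula and (5) give
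$$v(f(b_k))\le c_6\,\mathrm{ht}(f(b_k))\le c_7LQ^k+O_L(1).$$
On the other hand, (3) gives
$$v(f(b_k))\ge(Q^k-1)\,T\min_iv(\beta_i)-O_L(1).$$
Dividing by $Q^k$ and passing to the limit, we find $T\le c_8L$. This contradicts (6) when $L$ is large. ∎

## 5. Application to Lubin–Tate space

### 5.1. Monomial families

A *monomial family* is a tuple $x(z)$ in which each coordinate is either $0$ or of the form $\zeta z^a$, with $\zeta$ a root of unity and $a\in\mathbb N^r\setminus\{0\}$. The following device goes back to Loxton and van der Poorten [LP].

**Lemma 5.1.** *Let $\alpha\neq0$ be a finite tuple of algebraic numbers of absolute value less than $1$. There are a monomial family $x(z)$ and a tuple $\beta$ as in Section 2.2 such that $\alpha=x(\beta)$.*

*Proof.* The non-zero $\alpha_i$ span a subspace $\Lambda$ of the $\mathbb Q$-vector space $\overline{\mathbb Q}^\times\otimes\mathbb Q$. Let $r$ be its dimension. The valuation is a linear form on $\Lambda$, and the ray generated by each non-zero $\alpha_i$ meets the affine hyperplane $v=1$ in a point.

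Choose a rational simplex of dimension $r-1$ in this hyperplane which contains all these points. Its vertices form a basis of $\Lambda$ in which the $\alpha_i$ have non-negative coordinates. After dividing the basis by a suitable integer, these coordinates are integers. Take for $\beta_1,\dots,\beta_r$ lifts of the basis to $\overline{\mathbb Q}^\times$. ∎

**Lemma 5.2.** *Let $x(z)$ be a monomial family with $n-1$ coordinates. Then $\Phi(x(z))$ is a Frobenius product for $Q=q^m$, whenever $m$ is sufficiently divisible. It has the same group as $\Phi(x(z)^Q)$.*

*Proof.* Take $m$ divisible by $n$ and such that $\zeta^{Q^2}=\zeta^Q$ for the roots of unity $\zeta$ occurring in $x$. The family $x'=x^Q$ satisfies $\sigma(x')=x'^{\,Q}$. By (2), $\Phi(x')$ is a Frobenius product with $M=M_Q(x')$. Again by (2), $\Phi(x)=M_Q(x)\Phi(x')$, where $M_Q(x)\in\mathrm{SL}_n(S)$. Both assertions follow. ∎

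*Proof of Theorem A.* If all the points are zero there is nothing to prove. Otherwise apply Lemma 5.1 to the tuple of all their coordinates, and write $\alpha^{(j)}=x^{(j)}(\beta)$. By Lemma 5.2, $(\Phi(x^{(j)}(z)))_j$ is a Frobenius product with values in $\mathrm{SL}_n^s$. We conclude by Theorem 4.1 and Proposition 3.3(2). ∎

### 5.2. The Newton cocharacter of the generic point

Let $x(z)$ be a non-zero monomial family with $n-1$ coordinates. Let $h$ be the smallest index with $x_h\neq0$, and let $H\subset\mathrm{SL}_n$ be the group of $\Phi(x(z))$.

**Proposition 5.3.** *The group $H$ has a cocharacter $\nu$ whose weights on the standard representation are $h-n$, with multiplicity $h$, and $h$, with multiplicity $n-h$.*

*Proof.* By Lemma 5.2 we may assume that $\sigma(x)=x^Q$. Then $M=M_Q(x)$, and the roots of unity occurring in $x$ have order prime to $p$. We may take $u_0$ in a direct sum of tensor powers of the standard representation. Let $E|F$ be a finite extension containing these roots of unity and the coefficients of $w_0$. After replacing $Q=q^m$ by a power, we may assume that the residue field of $E$ is contained in $\mathbb F_Q$.

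Let $\kappa$ be an algebraic closure of $\overline{\mathbb F}_q(z)$. Let $\Omega_F$ be the complete unramified extension of $F$ with residue field $\kappa$, and let $\sigma_q$ be its Frobenius. Let $E_0$ be the maximal unramified subextension of $E|F$. The field $\Omega=E\otimes_{E_0}\Omega_F$ carries the automorphism $\sigma=1\otimes\sigma_q^m$.

Sending each $z_j$ to its Teichmüller representative gives a $\sigma$-equivariant embedding $E[z]\hookrightarrow\Omega$. Each $x_i$ becomes a Teichmüller representative in $\Omega_F$, so $\sigma_q(x_i)=x_i^q$. Put $\varphi=A(x)\sigma_q$, acting on $\Omega_F^n$. After extension of scalars to $\Omega$, formula (2) reads
$$M\sigma=\pi^{-m(n-1)/n}\varphi^m .\tag{7}$$

Let $\mathsf V=\pi\varphi^{-1}$. The definition of $A$ gives
$$\pi e_0=\mathsf V(x_1e_0+e_1),\qquad e_j=\mathsf V(x_{j+1}e_0+e_{j+1})\ \ (1\le j\le n-2),\qquad e_{n-1}=\mathsf Ve_0 .$$
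So $e_0$ is a cyclic vector for $\mathsf V$, with equation
$$\pi e_0=\mathsf V^h(x_he_0)+\dots+\mathsf V^{n-1}(x_{n-1}e_0)+\mathsf V^ne_0 .$$
Here $x_h$ is a unit. The Newton polygon of this equation shows that $\mathsf V$ has slope $1/h$ with multiplicity $h$, and slope $0$ with multiplicity $n-h$. By (7), the slopes of $M\sigma$ are
$$\frac m{nh}(h-n)\quad\text{and}\quad\frac m{nh}\,h,$$
with the same multiplicities.

The slope decomposition of $\Omega^n$ therefore defines a cocharacter $\nu'$ of $\mathrm{SL}_{n,\Omega}$ with the weights of the statement. This decomposition is compatible with tensor products. As $M\sigma(w_0)=w_0$, the vector $w_0$ has slope zero and is fixed by $\nu'$. Over an algebraic closure of $\Omega$, the stabilizer of $w_0$ is conjugate to $H$. So $H$ has a cocharacter with these weights over that field. Conjugating it into a maximal torus of $H$ gives one over $\overline{\mathbb Q}$. ∎

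### 5.3. Computation of the group

We recall a result of Serre [Se, Proposition 5]. Let $V=V_0\oplus V_1$ be a vector space over an algebraically closed field of characteristic zero, where $\dim V_0$ and $\dim V_1$ are non-zero and coprime. Let $\Gamma\subset \mathrm{GL}(V)$ be a connected reductive group which acts irreducibly. Suppose that $\Gamma$ contains the maps which are the identity on $V_0$ and a homothety on $V_1$. Then $\Gamma=\mathrm{GL}(V)$.

**Proposition 5.4.** *The group $H$ stabilizes no line in the standard representation or in its dual. If $h$ is prime to $n$, then $H=\mathrm{SL}_n$.*

*Proof.* By Proposition 3.3(3), $H$ acts trivially on any line it stabilizes. Since $\nu$ has no zero weight on these two representations, the first assertion follows.

Let $W$ be a subspace of the standard representation stable under $H$. Let $a$ and $b$ be the multiplicities in $W$ of the weights $h-n$ and $h$. The group $H$ acts trivially on $\det W$, so $a(h-n)+bh=0$. That is,
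$$h\dim W=an .$$
If $h$ is prime to $n$, then $\dim W$ is $0$ or $n$. So $H$ acts irreducibly, and is therefore reductive. It is connected by Proposition 3.3(2). Serre's proposition applies to $\Gamma=\mathbb G_m\cdot H$ and to the weight spaces of $\nu$. It gives $\Gamma=\mathrm{GL}_n$, whence $H=\mathrm{SL}_n$. ∎

*Proof of Theorem B.* Write $\alpha=x(\beta)$ as in Lemma 5.1, and put $\theta=\Phi(\alpha)$. By Theorem 4.1, the Zariski closure of $\theta$ is $\theta H$. Assertion (2) follows at once from Proposition 5.4.

Suppose that $\breve\pi(\alpha)$ is algebraic. The morphism which sends a matrix to the line spanned by its first row is then constant on $\theta H$. So $H$ stabilizes the line spanned by the first row of $\theta$. This contradicts Proposition 5.4. ∎

**Corollary 5.5.** *Every non-zero point of the fibre of $\breve\pi$ through the origin has a transcendental coordinate.*

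The origin is the canonical lifting. In height two, the other points of this fibre are quasi-canonical liftings in the sense of Gross [Gr].

**Remark 5.6.** Some hypothesis is necessary in Theorem B(2). Let $e>1$ divide $n$, and suppose that $\alpha_i=0$ whenever $e\nmid i$. Then every factor of $\Phi(\alpha)$ is block diagonal, the blocks being indexed by the classes modulo $e$.

## 6. Derivatives of the period map

### 6.1. Jets as Frobenius products

For $N\geq0$ put
$$\mathcal R_N=\overline{\mathbb Q}[\epsilon_1,\dots,\epsilon_{n-1}]/\mathfrak m^{N+1},\qquad\mathfrak m=(\epsilon_1,\dots,\epsilon_{n-1}).$$
Let $J_N$ be the algebraic group $\mathrm{SL}_n(\mathcal R_N)$ over $\overline{\mathbb Q}$. It acts on the $\overline{\mathbb Q}$-vector space $\mathcal R_N^n$ with determinant $1$. Take $z=x$ and $Q=q^n$, and put
$$\Phi_N(x,\lambda)=\Phi(x_1e^{\lambda\epsilon_1},\dots,x_{n-1}e^{\lambda\epsilon_{n-1}}).$$
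The substitution $\sigma$ sends $x_ie^{\lambda\epsilon_i}$ to its $Q$-th power. By (2), $\Phi_N$ is therefore a Frobenius product with values in $J_N$.

**Lemma 6.1.** *Let $\delta=\sum_ia_ix_i\,\partial/\partial x_i$, with the $a_i\in\overline{\mathbb Q}$ not all zero. Then $\Theta=\delta(\Phi)\Phi^{-1}$ is not a polynomial.*

*Proof.* Write $C=1+X$ and $X_a=\delta(X)=\sum_ia_ix_iE_{0i}$. We have $C^{-1}=1-X$ and $X_aX=0$. Differentiating (1) gives
$$\Theta=X_a+q\,(1+X)\,B\,\Theta(x^q)\,B^{-1}(1-X).\tag{8}$$
Since $\Theta(0)=0$, the series $\Theta-X_a$ has order at least $q$. Put $X'=BX_a(x^q)B^{-1}$. Substituting in (8), we get
$$\Theta=X_a+q(1+X)X'(1-X)+(\text{terms of degree}\ge q^2).$$
As $q+1<q^2$, the homogeneous part of degree $q+1$ of $\Theta$ is $q(XX'-X'X)$.

Because $Be_0=e_1$, the only non-zero row of $X'$ is the row of index $1$. The row of index $0$ of $XX'-X'X$ is $x_1$ times that row, so it is not zero.

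If $\Theta$ were a polynomial of degree $D$, we would thus have $D\geq q+1$. But (8), solved for $\Theta(x^q)$, gives $qD\le D+2$. Together these give $q^2-1\le2$, which is impossible. ∎

**Proposition 6.2.** *The group $H_N$ of $\Phi_N$ is $J_N$.*

*Proof.* Write $\mathfrak g=\mathfrak{sl}_n$. For $N=0$ the assertion is Proposition 5.4, with $h=1$. By Remark 3.4, $H_N$ maps onto $H_{N'}$ whenever $N'\le N$.

Take $N=1$. The kernel of $H_1\to\mathrm{SL}_n$ is a subrepresentation of $\mathfrak g\otimes\mathfrak m/\mathfrak m^2$. It is therefore of the form $\mathfrak g\otimes U$. Suppose that $U\ne\mathfrak m/\mathfrak m^2$. Choose a surjection
$$\mathcal R_1\to\overline{\mathbb Q}[\epsilon]/(\epsilon^2),\qquad\epsilon_i\mapsto a_i\epsilon,$$
which kills $U$. The image $H'$ of $H_1$ in $\mathrm{SL}_n(\overline{\mathbb Q}[\epsilon]/(\epsilon^2))$ is isomorphic to $\mathrm{SL}_n$. The image of $\Phi_1$ is $(1+\epsilon\lambda\Theta)\Phi$, with $\Theta$ as in Lemma 6.1.

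The group $\mathrm{SL}_n(\overline{\mathbb Q}[\epsilon]/(\epsilon^2))$ acts on $\mathfrak g$ by affine transformations:
$$(1+\epsilon Y)g\cdot c=Y+gcg^{-1}.$$
Being reductive, $H'$ has a fixed point $c$. The vector $(c,1)$ of the associated linear representation $\mathfrak g\oplus\overline{\mathbb Q}$ is polynomial by Proposition 3.3(3). This means that $\lambda\Theta+\Phi c\Phi^{-1}$ is a polynomial. Its coefficient of $\lambda$ is $\Theta$, and this contradicts Lemma 6.1. Hence $H_1=J_1$.

Now take $N\ge2$. Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, the abelianization of the nilpotent Lie algebra $\mathfrak g\otimes\mathfrak m$ is $\mathfrak g\otimes\mathfrak m/\mathfrak m^2$. By the case $N=1$, the subalgebra $\mathrm{Lie}(H_N)\cap(\mathfrak g\otimes\mathfrak m)$ maps onto this abelianization. So it equals $\mathfrak g\otimes\mathfrak m$, and $H_N=J_N$. ∎

### 6.2. Proof of Theorem C

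Take $s$ disjoint sets of variables $x^{(1)},\dots,x^{(s)}$. Consider the Frobenius product
$$\Psi=\big(\Phi_N(x^{(j)},\lambda)\big)_{1\le j\le s},$$
with values in $J_N^s$. Let $u$ be a polynomial vector for $\Psi$. Setting $x^{(j')}=0$ for $j'\ne j$ shows that $u$ is polynomial for the $j$-th factor alone. By Proposition 6.2, $u$ is fixed by this factor. Hence the group of $\Psi$ is $J_N^s$.

Apply Theorem 4.1, taking for $\beta$ the tuple of all coordinates of the $\alpha^{(j)}$. The point $(\Phi_N(\alpha^{(j)},1))_j$ is generic in $J_N^s$ over $\overline{\mathbb Q}$. On the open subset of $J_N$ where $g_{00}$ is invertible, the map $g\mapsto(g_{0i}/g_{00})_{1\le i\le n-1}$ is onto $\mathcal R_N^{n-1}$. So the coefficients of the truncated series
$$(f_i/f_0)\big(\alpha^{(j)}_1e^{\epsilon_1},\dots,\alpha^{(j)}_{n-1}e^{\epsilon_{n-1}}\big)\in\mathcal R_N\otimes\mathbb C_p$$
are algebraically independent.

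For each $j$, the elements $\alpha_l^{(j)}(e^{\epsilon_l}-1)$ generate $\mathfrak m$. The coefficients above therefore differ from the derivatives of order at most $N$ by an invertible linear transformation over $\overline{\mathbb Q}$. As $N$ is arbitrary, the first assertion follows.

For the second, Propositions 6.2 and 3.3(1) show that $\Phi_N$ is generic in $J_N$ over $\overline{\mathbb Q}(x,\lambda)$. The same argument shows that the series $\partial^a(f_i/f_0)$ are algebraically independent over $\overline{\mathbb Q}(x)$. They have algebraic coefficients, so they remain independent over $\mathbb C_p(x)$. ∎

**Remark 6.3.** In algebraic coordinates coming from a Shimura variety, the period map is a ratio of solutions of a Picard–Fuchs system. Theorem C shows that the change of variables from such coordinates to those of Gross and Hopkins is not algebraic. The two algebraic structures mentioned in the introduction are thus different.
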